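\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\hC}{\widehat{\mathcal C}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
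\DeclareMathOperator{\sign}{sign}

\title{Topological homology cobordism detects ambient volume and distinguishes lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the topological homology concordance group is not generated by knots in graph homology $3$-spheres, and that a concordance class can force the ambient manifold to have arbitrarily large simplicial volume. We combine Galois conjugation of representations with a finite-dimensional substitute for instanton theory. The substitute also shows that topologically homology cobordant lens spaces are homeomorphic.
\end{abstract}
\maketitle

\section{Introduction}

By Freedman's theorem \cite{Fre82}, every homology $3$-sphere bounds a contractible topological $4$-manifold. Topological homology cobordism becomes interesting only when the $3$-manifold carries a knot or has non-trivial first homology. This paper treats one problem of each kind.

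Let $\hC$ be the group of knots $(Y,K)$ in integral homology $3$-spheres, modulo locally flat concordance in topological homology cobordisms. In the smooth category, Levine \cite{Lev16} found classes that contain no knot in $S^3$. Hom--Levine--Lidman \cite{HLL22} showed that the knots in finitely many $3$-manifolds never generate the smooth group, and Zhou \cite{Zho21} found a subgroup $\ZZ^\infty$ in its quotient by the knots in $S^3$. These arguments use Heegaard Floer homology, and the introduction of \cite{HLL22} leaves the topological case open. Davis \cite{Dav25} proved that every knot in a homology sphere is equivalent to a knot in $S^3$ modulo any given term of the Whitney tower filtration, and conjectured that the same holds in $\hC$.

In another direction, Mares--Nozaki--Taniguchi \cite{MNT26} proved that graph manifolds do not generate the smooth homology cobordism group. They use instanton Floer theory to extend an $\SU(2)$-representation over every homology cobordism, and then pass to a Galois conjugate with non-zero volume. We carry this strategy into the topological category. It shows that neither $S^3$, nor all graph manifolds together with finitely many other manifolds, account for $\hC$.

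\begin{theorem}\label{thm:main}
Let $\mathcal Z$ be a finite set of homology $3$-spheres. Let $\mathcal G_{\mathcal Z}\subset\hC$ be the subgroup generated by all knots in graph homology $3$-spheres and all knots in members of $\mathcal Z$. Then $\hC/\mathcal G_{\mathcal Z}$ contains a subgroup isomorphic to $\ZZ^\infty$.
\end{theorem}

For a quantitative version, write $\|Y\|$ for the simplicial volume and define the \emph{ambient volume} of a class by
\[
\|[Y,K]\|=\inf\{\|Y'\| : [Y',K']=[Y,K]\text{ in }\hC\}.
\]
This is a group seminorm, and it vanishes on knots in graph manifolds.

\begin{theorem}\label{thm:volume}
\begin{enumerate}
\item The ambient volume is unbounded on $\hC$.
\item If $K$ is the core of the surgery solid torus in $Y=S^3_{1/2}(5_2^*)$, then $\|[Y,K]\|=\|Y\|\approx2.19$.
\end{enumerate}
\end{theorem}

The second problem goes back to Gilmer and Livingston \cite{GL83}: are homology cobordant lens spaces homeomorphic? They proved this when the order of the fundamental group is a prime power, by an argument valid in both categories. For smooth cobordisms, gauge theory removes the restriction on the order \cite{FS87,Mat88,Rub88}. In higher dimensions it cannot be removed \cite{CR88}. To our knowledge, the topological case in dimension three has remained open.

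\begin{theorem}\label{thm:lens}
If two oriented lens spaces are topologically homology cobordant, then there is an orientation-preserving diffeomorphism between them.
\end{theorem}

All three theorems rest on a count of flat connections that needs no smooth structure (Proposition~\ref{prop:count}). Theorem~\ref{thm:lens} uses only this count. The other two also require Galois conjugation, applied to the representations provided by the next theorem. A \emph{Riley arc} (Definition~\ref{def:arc}) is an arc $\alpha_\tau$, $0\le\tau\le\tau_*$, of $\SU(2)$-representations of a $2$-bridge knot group that starts at an abelian representation and is irreducible afterwards.

\begin{theorem}\label{thm:extension}
Let $K$ be a knot in a homology sphere $Y$ whose exterior $E$ is that of a $2$-bridge knot, and let $\alpha_\tau$ be a Riley arc. Let $W$ be the exterior of any topological homology concordance starting at $(Y,K)$. Then there is a path $\rho_t\colon\pi_1(W)\to\SU(2)$, $0\le t\le1$, such that $\rho_0$ is abelian and $\rho_t|_{\pi_1(E)}$ is conjugate to $\alpha_{\tau(t)}$. Here $\tau(t)$ is continuous, $\tau(0)=0$, $\tau(1)=\tau_*$, and $\tau(t)<\tau_*$ for $t<1$.
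\end{theorem}

Here is an outline. On a simplicial model of a $4$-manifold, flatness is an overdetermined system of equations. Poincar\'e duality gives a quadratic form that vanishes on the curvature to leading order. We may therefore discard a maximal positive subspace of the equations without gaining new solutions. This is the analogue of replacing $F=0$ by $F^+=0$. A Borsuk--Ulam argument then shows that the solution set through an abelian representation cannot be compact when its expected dimension is positive.

For lens spaces the solution set is compact, so a twisted signature must vanish. For knots it must run to the end of the arc. If the meridian of $K$ dies there, we obtain a representation of the ambient cobordism, and the volumes of its Galois conjugates bound $\|Y'\|$ from below.

\begin{remark}
The passage from an $\SU(2)$-representation to simplicial volume through Galois conjugation is the idea of \cite{MNT26}. The parity argument imitates the smooth arguments of \cite{FS87,Mat88,Rub88}. Smooth extension theorems for concordances, in the spirit of Theorem~\ref{thm:extension}, are due to Daemi--Scaduto \cite{DS20} and Imori \cite{Imo21}. The arcs themselves are classical \cite{FK91}. Keeping half of an obstruction space, and the isotropy of the normal cone, are ideas of Borisov--Joyce \cite{BJ17} and Oh--Thomas \cite{OT23} for sheaves on Calabi--Yau fourfolds. We prove the versions that we need.
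\end{remark}

\begin{remark}
In $\hC$, the class of $(Y,K)$ equals that of the same knot in $Y\#-Y$, and $Y\#-Y$ bounds a smooth homology ball. So Theorems~\ref{thm:main} and~\ref{thm:volume}(1) also hold for the smooth group of \cite{HLL22}, where they strengthen the results quoted above.
\end{remark}

All manifolds are oriented, and $4$-manifolds are compact and topological. We view $\SU(2)$ as the unit quaternions, with $i=\diag(i,-i)$. We write $\g=\mathfrak{su}(2)=\ttt\oplus\ttt^\perp$, where $\ttt=\RR i$ and $\ttt^\perp=\CC j$. Conjugation by $i$ is denoted by $\iota$.

\section{Preliminaries}

\subsection{Volumes and Galois conjugates}

For a closed $3$-manifold $Y$ and $\rho\colon\pi_1(Y)\to\SL(2,\CC)$, the volume $\Vol(Y,\rho)$ is the value on $[Y]$ of the pullback of the volume class of the discrete group $\SL(2,\CC)$. It is additive under connected sum and changes sign with the orientation. It agrees on the two ends of a topological cobordism over which $\rho$ extends. We use three further facts. Let $v_3$ be the volume of the regular ideal tetrahedron.
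\begin{enumerate}
\item[(V1)] We have $|\Vol(Y,\rho)|\le v_3\|Y\|$ \cite{Rez96}. Equality holds for a lift of the holonomy of a hyperbolic structure.
\item[(V2)] The volume is constant on connected components of $\operatorname{Hom}(\pi_1(Y),\SL(2,\CC))$ \cite{Rez96}.
\item[(V3)] For the exterior $E$ of a hyperbolic knot $J$ there is a volume $\Vol(E,\rho)$, continuous in $\rho$. Its absolute value is at most the hyperbolic volume $\vol(J)$, with equality exactly for discrete faithful $\rho$. If $\rho$ factors through a Dehn filling $Y$, then $\Vol(E,\rho)=\Vol(Y,\rho)$. See \cite[Section~2.5]{Dun99} and \cite{Fra04,BBI21}.
\end{enumerate}

For a field automorphism $\sigma\in\Aut(\CC)$, the \emph{Galois conjugate} $\rho^\sigma$ is obtained by applying $\sigma$ to all matrix entries. Every embedding of a number field $F\subset\CC$ into $\CC$ extends to such a $\sigma$. If $\rho$ extends over a cobordism, then so does $\rho^\sigma$.

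\subsection{Riley arcs}

Let $J$ be a $2$-bridge knot with exterior $E$, determinant $p$ and Alexander polynomial $\Delta$. Write $\pi_1(E)=\langle\mu,\nu\mid w\mu=\nu w\rangle$, and let $\lambda$ be the longitude commuting with the meridian $\mu$. Put
\[
\rho_{M,u}(\mu)=\begin{pmatrix}M&M^{-1}\\0&M^{-1}\end{pmatrix},\qquad
\rho_{M,u}(\nu)=\begin{pmatrix}M&0\\-Mu&M^{-1}\end{pmatrix},\qquad x=M^2+M^{-2}.
\]
Then $\tr\rho_{M,u}(\mu\nu^{-1})=2+u$.

We recall the properties of the Riley polynomial $\phi(x,u)\in\ZZ[x,u]$ \cite{Ril84}. Up to a unit it is an entry of $\rho_{M,u}(w\mu)-\rho_{M,u}(\nu w)$. The matrices define a representation exactly when $\phi=0$, and every irreducible representation is conjugate to one of these. Up to a unit, $\phi(x,0)=\Delta(M^2)$. Up to sign, $\phi$ is monic of degree $(p-1)/2$ in $u$. The roots of $\phi(-2,u)$, which give the binary dihedral representations, are $2\cos(2\pi k/p)-2$ for $1\le k\le(p-1)/2$. In particular, $\phi$ is irreducible over $\QQ$ when $p$ is prime.

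\begin{definition}\label{def:arc}
Let $x(\tau)$ be an analytic function near $[0,\tau_*]$ such that
\[
\phi(x(\tau),-\tau)=0,\qquad\partial_x\phi(x(\tau),-\tau)\ne0,\qquad-2<x(\tau)<2-\tau.
\]
Write $x(\tau)=2\cos2s(\tau)$ with $0<s<\pi/2$. For $z\in\CC$ with $\tau=|z|^2$, set
\[
\alpha^z(\mu)=e^{is},\qquad
\alpha^z(\nu)=\cos s+\Bigl(\sin s-\frac{\tau}{2\sin s}\Bigr)i+\sqrt{1-\frac{\tau}{4\sin^2s}}\;zj.
\]
We call $\alpha_\tau=\alpha^{\sqrt\tau}$, $0\le\tau\le\tau_*$, a \emph{Riley arc}.
\end{definition}

For $z\ne0$ these two unit quaternions do not commute, and $\tr\alpha^z(\mu\nu^{-1})=2-\tau$. So $\alpha^z$ is an irreducible representation, conjugate to $\rho_{e^{is},-\tau}$. The representation $\alpha^0$ is abelian. The family is analytic in $z$, and conjugation by $e^{i\theta}$ multiplies $z$ by $e^{2i\theta}$. Since $\lambda$ commutes with $\mu$, we have $\alpha^z(\lambda)=e^{i\ell(\tau)}$ for an analytic function $\ell$ with $\ell(0)=0$. Cohomology below is twisted by $\Ad\alpha^z$.

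\begin{lemma}\label{lem:arc}
\begin{enumerate}
\item For $z\ne0$, the space $H^1(E;\g)$ is one-dimensional and injects into $H^1(\partial E;\g)$. Moreover $(s'(\tau),\ell'(\tau))\ne0$.
\item For $z=0$, we have $\dim_\RR H^1(E;\ttt^\perp)=2$ and $\ell'(0)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A first-order deformation keeps $\tr\mu=\tr\nu$. As $M\ne\pm1$, it is tangent to the family $\rho_{M,u}$ up to conjugation, and it satisfies $d\phi=0$. Hence $\dim H^1\le1$. The derivative of the arc is a non-zero class because it changes $u$. By duality, the image of $H^1(E;\g)$ in $H^1(\partial E;\g)=H^1(\partial E;\ttt)=\RR^2$ is a line. So restriction is injective, and $(s',\ell')$ spans the image.

(2) Here $\ttt^\perp=\CC_\omega$, where $\omega=e^{2is(0)}$ is a simple root of $\Delta$. So $H^1(E;\CC_\omega)$ and $H^2(E;\CC_\omega)$ are complex lines, and $\partial E$ is acyclic. For real $z$, expand
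\[
\alpha^z(\gamma)=\exp\bigl(zv(\gamma)+z^2v_2(\gamma)+\cdots\bigr)\alpha^0(\gamma).
\]
Since $\alpha^{-z}=\iota\alpha^z$, the cochains $v$ and $v_2$ take values in $\ttt^\perp$ and $\ttt$ respectively. The cocycle $v$ vanishes on $\pi_1(\partial E)$ but not on $\nu$, so it generates $H^1(E;\CC_\omega)$.

The second-order equation is $\delta v_2=-\frac12[v\cup v]$, and $[aj,bj]=2i\operatorname{Im}(\bar ab)$. Evaluating on a Seifert surface gives
\[
\ell'(0)=\pm\operatorname{Im}\langle\bar v\cup v\cup h_\mu,[E]\rangle,
\]
where $h_\mu$ generates $H^1(E;\ZZ)$. The bracket is purely imaginary by graded commutativity. Up to a non-zero scalar, $\cup\,h_\mu\colon H^1(E;\CC_\omega)\to H^2(E;\CC_\omega)$ is the Bockstein for $\CC[t]/(t-\omega)^2$. It is an isomorphism because the root is simple. By duality, the bracket is non-zero.
\end{proof}

\subsection{Two elementary lemmas}

For a quadratic form $q$ on a Euclidean space $V$ and a linear map $\delta$ from $V$ to another, put
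\[
n(q,\delta)=\rk\delta+(\text{positive index of }q|_{\ker\delta}).
\]

\begin{lemma}\label{lem:index}
The positive index of $q+\kappa|\delta(\cdot)|^2$ is at most $n(q,\delta)$, with equality for large $\kappa$. In particular, $n$ is lower semicontinuous.
\end{lemma}

\begin{proof}
A positive subspace meets $\ker\delta$ in codimension at most $\rk\delta$. Conversely, if $P\subset\ker\delta$ is positive for $q$, then $P\oplus(\ker\delta)^\perp$ is positive for large $\kappa$.
\end{proof}

The next lemma is a form of a theorem of Conner and Floyd \cite{CF64}.

\begin{lemma}\label{lem:parity}
Let $\iota$ be a smooth involution of a manifold $U$ and of a vector bundle $\mathcal V\to U$. Let $f$ be an equivariant section with compact zero set. Suppose that exactly one zero $m_0$ is fixed, and that $df\colon(T_{m_0}U)^\iota\to\mathcal V_{m_0}^\iota$ is an isomorphism. Then $\dim U\le\rk\mathcal V$.
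\end{lemma}

\begin{proof}
Suppose that $k=\dim U-\rk\mathcal V>0$. Consider the section $(f,0)$ of $\mathcal V\oplus\RR^k$, where $\iota$ acts on $\RR^k$ by $-1$. The $(-1)$-eigenspaces of source and target at $m_0$ have equal dimension. So a small equivariant perturbation, vanishing on $U^\iota$, makes $m_0$ non-degenerate. A second one, supported where $\iota$ acts freely, makes all other zeros non-degenerate. These come in pairs, so the mod $2$ Euler number is $1$. But the sections $(f,c)$ have no zeros for $c\ne0$, so it is $0$.
\end{proof}

\section{Results from Poincar\'e duality}

\subsection{Counting flat connections}\label{sec:count}

Let $W$ be a connected $4$-manifold with non-empty boundary such that
\begin{equation}\label{eq:standing}
\chi(W)=0,\qquad H_2(W;\RR)=0,\qquad H^1(W;\RR)\to H^1(\partial W;\RR)\text{ is injective}.
\end{equation}
Triangulate $\partial W$. Since $W$ has finite homotopy type \cite{Wes77}, there is a finite simplicial complex $X\supset\partial W$ with $(X,\partial W)\simeq(W,\partial W)$. Order its vertices, and choose a fundamental chain $[W]$ with boundary $[\partial W]$. A cochain is called \emph{relative} if it vanishes on $\partial W$. Let $c_k$ be the dimension of the space of relative $\g$-valued $k$-cochains, and put $C=c_2-c_1+c_0$.

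Fix a $\mathrm U(1)$-valued $1$-cocycle $d$ on $X$. A \emph{connection} $A$ assigns to each edge $e$ a matrix $A_e\in\mathrm U(2)$ with determinant $d_e$. When $A$ is nearly flat, define its curvature, coboundary and cup product by
\begin{align*}
F_{012}&=\log(A_{01}A_{12}A_{02}^{-1})\in\g,\\
(\delta a)_{0\dots k+1}&=\Ad(A_{01})a_{1\dots k+1}+\textstyle\sum_{r\ge1}(-1)^ra_{0\dots\hat r\dots k+1},\\
(a\cup b)_{0\dots k+l}&=\langle a_{0\dots k},\Ad(A_{0k})b_{k\dots k+l}\rangle,
\end{align*}
with the invariant inner product normalized by $\langle i,i\rangle=1$. For a path of connections put $\xi=\dot AA^{-1}$. Expanding the definitions gives
\begin{equation}\label{eq:identities}
\delta F=O(|F|^2),\qquad\dot F=\delta\xi+O(|F||\xi|),\qquad
\delta(a\cup b)=\delta a\cup b+(-1)^ka\cup\delta b+O(|F||a||b|).
\end{equation}

Put $Q(x,y)=\langle x\cup y,[W]\rangle$ and $q(x)=Q(x,x)$ for $2$-cochains. If $A$ is flat and $x,y$ are cocycles, then
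\begin{equation}\label{eq:stokes}
Q(\delta a,y)=\langle a\cup y,[\partial W]\rangle,\qquad Q(x,y)=Q(y,x)\ \text{ when $x$ or $y$ is relative}.
\end{equation}

\begin{definition}
A \emph{boundary family} is an $\iota$-equivariant analytic family of connections on $\partial W$, parametrized by an analytic manifold $\mathcal B$ on which $\iota$ acts with isolated fixed points. We require one of the following.
\begin{enumerate}
\item[(i)] All the connections are flat. In this case we put $\eta=0$.
\item[(ii)] The curvature is a multiple of a nowhere zero, $\iota$-invariant analytic family $\eta\colon\mathcal B\to C^2(\partial W;\ttt)$. Moreover, along every analytic path in $\mathcal B$,
\begin{equation}\label{eq:boundary}
\langle\xi\cup\eta,[\partial W]\rangle=O(|F|).
\end{equation}
\end{enumerate}
\end{definition}

Collapse each component of $\partial W$ to a point, and choose a maximal tree in the resulting graph. Set $A_e=\diag(d_e,1)$ on this tree, and let $\mathcal E$ be the set of remaining edges outside $\partial W$. Let $\M$ be the manifold of pairs consisting of a point of $\mathcal B$ and a connection on $\mathcal E$. If $\partial W$ has $b$ components, then
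\begin{equation}\label{eq:dim}
\dim\M=\dim\mathcal B+c_1-c_0-3(b-1).
\end{equation}

Let $Z\subset\M$ be the set of flat connections. It is an analytic set, hence locally path connected. Near $Z$, the curvature is an equivariant analytic section of the bundle
\[
V=C^2(X,\partial W;\g)\oplus\RR\eta,
\]
where $\eta$ is extended by zero.

\begin{lemma}\label{lem:isotropy}
Let $Z_0\subset Z$ be compact and $\epsilon>0$. Then $|q(F)|\le\epsilon|F|^2$ on a neighborhood of $Z_0$.
\end{lemma}

\begin{proof}
Otherwise the curve selection lemma for semianalytic sets gives an analytic path $m(t)$ with $m(0)\in Z_0$ and $|q(F)|>\epsilon|F|^2$ for small $t>0$. Write $F=t^kv(t)$ with $k\ge1$ and $v(0)\ne0$. By \eqref{eq:identities},
\[
\delta\xi=kt^{k-1}v+O(t^k),\qquad\delta v=O(t^k).
\]
The restriction of $v$ to $\partial W$ is a bounded multiple of $\eta$. The Leibniz rule and \eqref{eq:boundary} now give
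\[
kt^{k-1}q(v)=Q(\delta\xi,v)+O(t^k)=\langle\xi\cup v,[\partial W]\rangle+O(t^k)=O(t^k).
\]
So $q(v(0))=0$, a contradiction.
\end{proof}

For $m\in Z$, put $n^\pm(m)=n(\pm q,\delta|_{V_m})$.

\begin{proposition}\label{prop:count}
Let $Z_0$ be a compact connected component of $Z$. Suppose that
\begin{enumerate}
\item[(a)] $n^++n^-$ is constant on $Z_0$;
\item[(b)] $Z_0$ contains exactly one fixed point $m_0$ of $\iota$;
\item[(c)] every $\ttt$-valued cocycle in $V_{m_0}$ is relative.
\end{enumerate}
Then $\dim\M\le\rk V-n^\pm(m_0)$ for both signs.
\end{proposition}

\begin{proof}
By symmetry we treat $n^+$. Both $n^+$ and $n^-$ are lower semicontinuous, so by (a) they are constant on $Z_0$. By Lemma~\ref{lem:index} and compactness, there is a single $\kappa$ for which $q_\kappa=q+\kappa|\delta(\cdot)|^2$ has positive index $n^+$ everywhere on $Z_0$.

The eigenvectors for the $n^+$ largest eigenvalues of $q_\kappa$ then span a smooth invariant subbundle $N\subset V$ over a small invariant neighborhood $U$ of $Z_0$. On $N$ we have $q_\kappa\ge\epsilon|\cdot|^2$ for some $\epsilon>0$. By Lemma~\ref{lem:isotropy} and \eqref{eq:identities}, we can shrink $U$ so that $q_\kappa(F)\le\frac\epsilon2|F|^2$ and $U\cap Z=Z_0$. Hence $F\in N$ only if $F=0$. The induced section $f$ of $V/N$ has zero set exactly $Z_0$.

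The fixed tangent space at $m_0$ is $\ttt^{\mathcal E}$, and there $dF=\delta$. By \eqref{eq:standing}, $\delta$ maps $\ttt^{\mathcal E}$ isomorphically onto the relative $\ttt$-valued $2$-cocycles, and all of these are relative coboundaries. By (c) they form the kernel of $\delta$ on $V^\iota_{m_0}$, and $q_\kappa$ vanishes on this kernel.

The number $n(q,\delta)$ is additive over the two eigenspaces of $\iota$. So the bound of Lemma~\ref{lem:index} is attained on each of them, and $\dim N^\iota_{m_0}=\rk(\delta|_{V^\iota_{m_0}})$. Thus $N^\iota_{m_0}$ is a complement to the kernel, and $df$ is an isomorphism on fixed parts. Now apply Lemma~\ref{lem:parity}.
\end{proof}

To compute $n^\pm$, let $n_0^\pm$ be the corresponding numbers defined with relative cochains only. Write $h^k(\partial W)=\dim H^k(\partial W;\g)$.

\begin{lemma}\label{lem:sum}
At every point of $Z$,
\[
n_0^++n_0^-=2C+h^0(\partial W)-h^1(\partial W),\qquad n_0^+-n_0^-=\sign(W;\g).
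\]
\end{lemma}

\begin{proof}
The second formula is the definition of the twisted signature. Put $h_k=\dim H^k(W,\partial W;\g)$, so that $h_0=0$. The rank of $\delta$ on relative $2$-cochains is $C-h_2+h_1$.

By duality, the rank $r$ of the intersection form is the rank of $H^2(W,\partial W;\g)\to H^2(W;\g)$. Also $\dim H^0(W;\g)=h_4$ and $\dim H^1(W;\g)=h_3$. The exact sequence of the pair gives
\[
r=h_2-h_1+h_3-h_4+h^0(\partial W)-h^1(\partial W).
\]
Since $\chi(W)=0$, we have $h_3-h_4=h_2-h_1$. Finally, $n_0^++n_0^-=2(C-h_2+h_1)+r$.
\end{proof}

\subsection{Lens spaces}

\begin{proof}[Proof of Theorem~\ref{thm:lens}]
Let $W$ be a homology cobordism from $L$ to $L'$, with $|H_1(W)|=p$. We may assume $p>2$. Let $\psi$ be a non-trivial character of $H_1(W)$, and let $\sigma_\psi$ be the signature of the Hermitian intersection form with coefficients in $\CC_\psi$. We claim that $\sigma_\psi=0$.

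Let $d$ be a cocycle representing $\psi$. Take $\mathcal B=\mathrm U(2)/\mathrm U(1)^2=S^2$. To a coset $[g]$ assign the flat connection $\diag(d,1)$ on $L$ and $g\diag(d,1)g^{-1}$ on $L'$. Then $Z$ is compact and $\eta=0$. Everywhere on $Z$ we have $h^0(\partial W)=2$ and $h^1(\partial W)=0$. So (a) and (c) of Proposition~\ref{prop:count} hold.

A fixed point of $Z$ has the form $\diag(d',d/d')$, where the cocycle $d'$ equals $d$ on $L$ and on the tree. Since $H_1(L)\cong H_1(W)$, it is cohomologous to $d$. As $\psi$ is non-trivial on $L'$, we have $[g]=[1]$, and then $d'=d$. So $m_0=\diag(d,1)$ is the only fixed point.

At $m_0$ we have $\g=\RR\oplus\CC_\psi$, so Lemma~\ref{lem:sum} gives $n^\pm(m_0)=C+1\pm\sigma_\psi$. By \eqref{eq:dim}, $\dim\M=c_1-c_0-1$. Proposition~\ref{prop:count}, applied to the component of $m_0$, gives
\[
c_1-c_0-1\le c_2-(C+1\pm\sigma_\psi)=c_1-c_0-1\mp\sigma_\psi .
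\]
This proves the claim.

The rest is the classical signature argument. Identify $H_1(W)$ with the group of $p$-th roots of unity. Let $\zeta$ act on the universal covers of $L$ and $L'$ by $(\zeta^a,\zeta^b)$ and $(\zeta^{a'},\zeta^{b'})$. Put
\[
R_{a,b}(\zeta)=\frac{(1+\zeta^a)(1+\zeta^b)}{(1-\zeta^a)(1-\zeta^b)}.
\]
The signature theorem \cite[Theorem~2.4, Proposition~2.12]{APS75} gives
\[
\sigma_\psi-\sign(W)=\pm\frac1p\sum_{\zeta\ne1}(\psi(\zeta)-1)\bigl(R_{a,b}(\zeta)-R_{a',b'}(\zeta)\bigr).
\]
This holds for topological $W$ too, since the left side vanishes on closed topological manifolds \cite[Section~14B]{Wal99}. Here it is zero for every $\psi$. Fourier inversion gives $R_{a,b}(\zeta)=R_{a',b'}(\zeta)$ for all $\zeta\ne1$. Clearing denominators, we obtain
\[
(1+\zeta^{a+b})(\zeta^{a'}+\zeta^{b'})=(1+\zeta^{a'+b'})(\zeta^a+\zeta^b)
\]
for all $\zeta$, including $1$. Hence, as multisets modulo $p$,
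\[
\{a',b',a+b+a',a+b+b'\}=\{a,b,a'+b'+a,a'+b'+b\}.
\]

After exchanging $a$ and $b$ if necessary, either $a'=a$ or $b'=-a$. Note that $2a\ne0$. In the first case, $\{b',2a+b\}=\{b,2a+b'\}$, so $b'=b$. In the second, $\{-a,a+b+a'\}=\{a,a'-a+b\}$, so $a'=-b$. Exchanging the coordinates of $\CC^2$ and conjugating both coordinates preserve orientation. So $L$ and $L'$ are diffeomorphic as oriented manifolds.
\end{proof}

\subsection{Concordances}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
A locally flat annulus has a normal bundle \cite[Section~9.3]{FQ90}. So $\partial W=E\cup(\partial E\times I)\cup E'$, and both $E\to W$ and $E'\to W$ are homology isomorphisms. Let $D$ be the double of $W$ along $E'$. Then
\[
\partial D=E_0\cup(\partial E\times[0,1])\cup E_1,
\]
where $E_0$ and $E_1$ are copies of $E$, and $E_0\to D$ is a homology isomorphism. So $D$ satisfies \eqref{eq:standing}. We apply Section~\ref{sec:count} to $D$ with $d=1$.

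\emph{Step 1: the boundary family.} Triangulate $E$, and give $\partial E\times[0,1]$ the standard prism triangulation, with level $0$ preceding level $1$. Choose a maximal tree of $E$ containing one of $\partial E$. This turns $\alpha^z$ into an equivariant analytic family of flat connections on $E$. On $\partial E$ the connection is $e^{ih_\tau}$, where
\[
h_\tau=s(\tau)h_\mu+\ell(\tau)h_\lambda
\]
and $h_\mu,h_\lambda$ are integral cocycles dual to $\mu,\lambda$. The cocycle $h_\mu$ extends over $E$.

Let $\mathcal B$ consist of the pairs $(z_0,z_1)$ such that $\tau_k=|z_k|^2<\tau_*+\epsilon$ and $|\tau_1-\tau_0|<\epsilon$, for a small $\epsilon$. Put $\alpha^{z_k}$ on $E_k$. On the prism put the connection
\[
\exp i\bigl(h_{\tau_0}+\vartheta\cup(h_{\tau_1}-h_{\tau_0})\bigr),
\]
where the $0$-cochain $\vartheta$ is the level. The curvature is $(\tau_1-\tau_0)\eta$, where $\eta$ is supported on the prism and given by
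\[
\eta=i\,\delta\vartheta\cup e,\qquad e=\frac{h_{\tau_1}-h_{\tau_0}}{\tau_1-\tau_0}.
\]
On $\tau_0=\tau_1$ we have $e=h'_{\tau_0}$. So $\eta\ne0$ by Lemma~\ref{lem:arc}.

Suppose that a $1$-cochain $a$ restricts to $ih$ on $\partial E\times\{0\}$. Only simplices with levels $(0,0,1,1)$ contribute to $a\cup\eta$, so
\begin{equation}\label{eq:prism}
\langle a\cup\eta,[\partial D]\rangle=\pm\langle h\cup e,[\partial E]\rangle .
\end{equation}
For $a=\xi$ we have $h=\dot\tau_0h'_{\tau_0}$, while $e=h'_{\tau_0}+O(|\tau_1-\tau_0|)$. The cup product on $H^1(\partial E)$ is skew, so \eqref{eq:boundary} holds.

\emph{Step 2: $n^++n^-=2C-2$ on $Z$.} On $Z$ we have $\tau_0=\tau_1$. Suppose first that $z_0\ne0$. Then $\alpha^{z_0}$ and $\alpha^{z_1}$ are conjugate by a diagonal matrix. Lemma~\ref{lem:arc}(1) and Mayer--Vietoris give $h^0(\partial D)=0$ and $h^1(\partial D)=2$. So $n_0^++n_0^-=2C-2$.

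Let $a$ be the cochain $\xi$ for the radial variation $\partial/\partial\tau_1$ of $z_1$, extended by zero. Then $x=\delta a$ is a cocycle restricting to $\eta$ on $\partial D$. Since $a$ vanishes at level $0$, equations \eqref{eq:stokes} and \eqref{eq:prism} show that $x$ lies in the radical of $q$ on the cocycles in $V$. Adjoining $x$ to the relative cochains changes neither the rank of $\delta$ nor the indices. So $n^\pm=n_0^\pm$.

Suppose now that $z_0=z_1=0$. Then $h^0(\partial D)=1$. By Lemma~\ref{lem:arc}(2), $h^1(\partial D)=1+4$, the two terms coming from $\ttt$ and $\ttt^\perp$. So $n_0^++n_0^-=2C-4$, and we must show that $n^\pm=n_0^\pm+1$.

If every cocycle in $V$ is relative, then passing from relative cochains to $V$ raises the rank of $\delta$ by one, as required. Otherwise there is a cocycle $x$ restricting to $\eta$. Let $a$ be the cocycle $ih_\mu$ on $\partial D$, extended by zero, and put $y=\delta a$. Then $y$ is a relative cocycle, orthogonal to all relative cocycles. By \eqref{eq:stokes} and \eqref{eq:prism},
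\begin{equation}\label{eq:hyperbolic}
Q(x,y)=Q(y,x)=\pm\langle h_\mu\cup h'_0,[\partial E]\rangle=\pm\ell'(0)\ne0 .
\end{equation}
So $x$ and $y$ span a hyperbolic plane, and adjoining $x$ raises both indices by one.

\emph{Step 3: the conclusion.} A fixed point of $Z$ is a diagonal flat connection with $z_0=z_1=0$. There is exactly one, say $m_0$, because $\alpha^0$ extends over $D$ and $H^1(D,\partial D;\mathrm U(1))\cong H_3(D;\mathrm U(1))=0$. At $m_0$ the cocycle $y$ is $\ttt$-valued, hence a relative coboundary. So \eqref{eq:hyperbolic} rules out a $\ttt$-valued cocycle restricting to $\eta$, and (c) holds.

The reflection of $D$ reverses orientation and preserves the abelian representation. Hence $\sign(D;\g)=0$ at $m_0$, and $n^\pm(m_0)=C-1$. But
\[
\dim\M=c_1-c_0+4>c_1-c_0+2=\rk V-n^\pm(m_0).
\]
By Proposition~\ref{prop:count}, the component of $m_0$ in $Z$ is not compact. Since $Z\cap\{\tau_0\le\tau_*\}$ is compact, there is a path in $Z$ from $m_0$ to a point with $\tau_0>\tau_*$. Stop it when $\tau_0$ first equals $\tau_*$, and restrict the holonomy to $\pi_1(W)$.
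\end{proof}

\section{Computations for hyperbolic homology $3$-spheres}

We begin with the explicit example.

\begin{proof}[Proof of Theorem~\ref{thm:volume}(2)]
The Riley polynomial of $5_2$ is
\[
\phi(x,u)=-(x^2-2)u+x(2+3u+2u^2)-(3+6u+3u^2+u^3).
\]
For $-0.1\le u\le0$ and $1\le x\le1.6$, we have $\partial_x\phi=-2xu+2+3u+2u^2>0$ and
\[
\phi(1,u)=-1-2u-u^2-u^3<0<0.2-1.76u+0.2u^2-u^3=\phi(1.6,u).
\]
So the zeros of $\phi$ in this rectangle form a Riley arc.

By \cite[Theorem~1.6 and Table~1]{MNT26}, $\pi_1(Y)$ has an $\SU(2)$-representation $\rho_1$ with $u\approx-0.0756$ and $M\approx0.9265+0.3762i$, one of whose Galois conjugates $\rho_1^\sigma$ lifts the holonomy of $Y$. Here $x\approx1.434$, so $\rho_1$ lies on the arc.

Suppose that $[Y',K']=[Y,K]$. By Theorem~\ref{thm:extension}, $\rho_1$ extends over the concordance exterior. The extension kills the meridian, so it descends to the cobordism from $Y$ to $Y'$. Let $\rho'$ be its restriction to $Y'$. By (V1),
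\[
v_3\|Y\|=|\Vol(Y,\rho_1^\sigma)|=|\Vol(Y',\rho'^\sigma)|\le v_3\|Y'\|.
\]
The numerical value of $\|Y\|$ is that of \cite[Theorem~1.2]{MNT26}.
\end{proof}

For the remaining statements we need infinitely many examples. Let $J$ be a hyperbolic $2$-bridge knot with prime determinant. Suppose that $\Delta$ has a root $e^{2is}$ with $0<s<\pi/2$. Let $s_J$ be the least such $s$, and suppose that this root is simple. The implicit function theorem gives a short Riley arc with $s(0)=s_J$.

By Lemma~\ref{lem:arc}(2), we can consider integers $n$ with $n\ell'(0)<0$. For large $|n|$, the function $s(\tau)+n\ell(\tau)$ decreases strictly from $s_J$ to $0$ on an interval $[0,\tau_n]$. Then $\alpha_{\tau_n}$ descends to the homology sphere $Y(J,n)$ obtained by filling along $\mu\lambda^n$.

\begin{proposition}\label{prop:galois}
Let $N\ge1$. For all such $n$ with $|n|$ large, the function $\sigma\mapsto\Vol(Y(J,n),\alpha_{\tau_n}^\sigma)$ on $\Aut(\CC)$ takes at least $N$ distinct values of absolute value greater than $\vol(J)-1$.
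\end{proposition}

We use the following case of the equidistribution theorem for small points \cite{Aut01}, \cite[Theorem~3.1]{Yua08}. Let $\Gamma$ be a smooth, projective, geometrically irreducible curve over a number field $F\subset\CC$, and let $f\in F(\Gamma)$ be non-constant. Let $P_n\in\Gamma(\overline\QQ)$ be distinct points such that the Weil height $h(f(P_n))$ tends to $0$. Then the $\operatorname{Gal}(\overline\QQ/F)$-orbits of the $P_n$ equidistribute to the normalized pullback by $f$ of the Haar measure on the unit circle. In particular, every open set meeting $\{|f|=1\}$ meets all but finitely many of these orbits.

\begin{proof}
Let $\Gamma$ be the irreducible component of $\{(M,u):\phi=0\}$ that contains the points $(e^{is(\tau)},-\tau)$. Let $L$ be the upper left entry of $\rho_{M,u}(\lambda)$. On the arc $L=e^{i\ell(\tau)}$, so $L$ and $ML^n$ are non-constant on $\Gamma$.

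The points $P_n$ with parameters $\tau_n$ satisfy $ML^n=1$. They are therefore algebraic, and they are distinct. On $\Gamma(\overline\QQ)$ we have $h(M)\le\kappa_1h(L)+\kappa_2$ for some constants. At $P_n$ we have $h(M)=|n|h(L)$. So $h(L(P_n))\to0$.

Since $\phi$ is irreducible over $\QQ$, the Galois group permutes the components of $\{\phi=0\}$ in the $(x,u)$-plane transitively. The map $(M,u)\mapsto(x,u)$ is finite. So some conjugate $\Gamma'$ of $\Gamma$ contains a point $P_\infty$ at which $\rho_{M,u}$ lifts the holonomy of $J$. There $L=\pm1$.

Choose a non-constant path in $\Gamma'\cap\{|L|=1\}$ starting at $P_\infty$. By (V3), $|\Vol(E,\rho_{M,u})|$ is continuous along it, equals $\vol(J)$ at $P_\infty$, and is smaller at all but finitely many points. So there are $N$ open subsets of $\Gamma'$, each meeting $\{|L|=1\}$, on which this function takes values in disjoint subintervals of $(\vol(J)-1,\vol(J))$.

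Apply equidistribution with $f=L$ to the conjugates of the $P_n$ on the smooth projective model of $\Gamma'$. For large $|n|$, each of the $N$ open sets contains a Galois conjugate of $P_n$. The corresponding representation still kills $\mu\lambda^n$, so (V3) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:family}
There are knots $J_1,J_2,\dots$ as above with $\vol(J_k)>k+1$ and $s_{J_1}>s_{J_2}>\cdots$.
\end{lemma}

\begin{proof}
Let $J$ be the boundary of a linear plumbing of $2g$ twisted annuli whose Seifert matrix $S$ has diagonal $(2,\dots,2,a)$, with $a\ge2$, and has ones just above the diagonal. This is a hyperbolic $2$-bridge knot. Its reduced alternating diagram has $4g-1$ twist regions, so $\vol(J)\to\infty$ with $g$, uniformly in $a$ \cite{Lac04}.

Let $B$ be the diagonal part of $S$, and let $P$ be the adjacency matrix of a path with $2g$ vertices. Up to a unit, $\Delta(e^{2is})=\det(2\sin s\,B-P)$. The Jacobi matrix $B^{-1/2}PB^{-1/2}$ has $2g$ distinct non-zero eigenvalues in $(-1,1)$, placed symmetrically about $0$. So all roots of $\Delta$ are simple and lie on the unit circle, and $2\sin s_J$ is the least positive eigenvalue. The product of the eigenvalues is $\pm1/\det B$. Hence $s_J\to0$ as $a\to\infty$.

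Let $d_r$ be the leading principal minors of $S+S^T$. For $r<2g$ they satisfy $d_r=4d_{r-1}-d_{r-2}$, with $d_0=1$ and $d_1=4$. So $d_{2g-2}$ is odd and coprime to $d_{2g-1}$. The determinant of $J$ is $2ad_{2g-1}-d_{2g-2}$, which is prime for infinitely many $a$ by Dirichlet's theorem. To construct $J_k$, choose first $g$ and then $a$ sufficiently large.
\end{proof}

For each $k$, apply Proposition~\ref{prop:galois} to $J_k$ with $N=k$ and fix a suitable $n$. Let $Y_k$ be the resulting homology sphere, $K_k$ the core of the filling, and $\gamma_k$ the representation $\alpha_{\tau_n}$. Thus
\begin{equation}\label{eq:values}
\sigma\mapsto\Vol(Y_k,\gamma_k^\sigma)\ \text{ takes at least $k$ values of absolute value greater than $k$}.
\end{equation}

\begin{lemma}\label{lem:combination}
Suppose that $[Y',K']=\sum_{l\le k}r_l[Y_l,K_l]$ in $\hC$, with $r_k>0$. Then there are a representation $\rho'\colon\pi_1(Y')\to\SU(2)$ and an integer $r\ge1$ such that
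\[
\Vol(Y',\rho'^\sigma)=r\Vol(Y_k,\gamma_k^\sigma)\quad\text{for all }\sigma\in\Aut(\CC).
\]
\end{lemma}

\begin{proof}
The knot $(Y_k,K_k)$ is concordant to the connected sum of $(Y',K')$, of $r_k-1$ copies of $-(Y_k,K_k)$, and of copies of $\pm(Y_l,K_l)$ with $l<k$. Apply Theorem~\ref{thm:extension} to this concordance and the arc ending at $\gamma_k$.

Call $\theta\in[0,\pi]$ the angle of an element of $\SU(2)$ with trace $2\cos\theta$. For $t<1$, the angle of the meridian under $\rho_t$ lies in $(0,s_{J_k}]$. At $t=1$ it is $0$. Restrict $\rho_t$ to the exterior of one summand $\pm(Y_l,K_l)$ with $l\le k$. This gives a path of $\SU(2)$-characters of the group of $J_l$, with the same angles on the meridian of $K_l$. It starts at the abelian character of angle $s_{J_k}$.

Let $\mathcal S_l$ be the set of abelian characters with angle in $(0,s_{J_k}]$, together with the characters of the arc before its endpoint if $l=k$. An abelian character of angle $s$ can be a limit of irreducible ones only if $\phi(2\cos2s,0)=0$. This does not happen for $0<s<s_{J_l}$. Near each point of the arc, the implicit function theorem shows that all irreducible $\SU(2)$-characters lie on the arc. Hence $\mathcal S_l$ is open and closed among the characters whose meridian angle lies in $(0,s_{J_k}]$.

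So the path stays in $\mathcal S_l$ for $t<1$. Its endpoint is either trivial or, when $l=k$, conjugate to $\gamma_k$. Let $r-1$ be the number of copies of $-Y_k$ on which the second alternative occurs.

The representation $\rho_1$ at the end of the path kills the meridian, so it descends to the ambient cobordism. Let $\rho'$ be its restriction to $\pi_1(Y')$. Comparing the volumes of a Galois conjugate on the two ends gives
\[
\Vol(Y_k,\gamma_k^\sigma)=\Vol(Y',\rho'^\sigma)-(r-1)\Vol(Y_k,\gamma_k^\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:volume}(1) and~\ref{thm:main}]
By Lemma~\ref{lem:combination}, \eqref{eq:values} and (V1), we have $\|[Y_k,K_k]\|\ge k/v_3$. This proves Theorem~\ref{thm:volume}(1).

The group $\Aut(\CC)$ permutes the finitely many irreducible components of the varieties $\operatorname{Hom}(\pi_1(Y),\SL(2,\CC))$ with $Y\in\mathcal Z$. Let $N$ be the order of the resulting permutation group.

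Every element of $\mathcal G_{\mathcal Z}$ is represented by a knot in a connected sum $Y'$ of graph manifolds and members of $\mathcal Z$, with either orientation. Graph manifolds have zero simplicial volume, so by (V1) their representations have zero volume. By (V2), for any representation $\rho'$ of $\pi_1(Y')$, the function $\sigma\mapsto\Vol(Y',\rho'^\sigma)$ takes at most $N$ values.

Suppose that a non-trivial linear combination of the classes $[Y_k,K_k]$ with $k>N$ lies in $\mathcal G_{\mathcal Z}$. After a change of sign, its last coefficient is positive. Lemma~\ref{lem:combination} and \eqref{eq:values} then give a $\rho'$ for which this function takes more than $N$ values, a contradiction. So these classes are linearly independent in $\hC/\mathcal G_{\mathcal Z}$.
\end{proof}

\end{document}
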